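\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lea}{\lessapprox}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bE}{\mathbf E}
\newcommand{\bV}{\mathbf V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Uniqueness and non-uniqueness below $L^2$]{Uniqueness and non-uniqueness for 1D cubic defocusing Schr\"odinger flows below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

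\begin{abstract}
Ifrim, Martinez and Tataru recently proved global dispersive bounds in $H^s$, $-\frac12<s<0$, for a large class of one-dimensional cubic defocusing Schr\"odinger flows. They left open whether these flows are well-posed in $H^s$, as the integrable cubic NLS is by a theorem of Harrop-Griffiths, Killip and Vi\c{s}an.

We show that the answer changes strictly between $L^2$ and the scaling exponent. For negative $s$ close to $0$, every equation in the class is well-posed in $H^s$, locally for large data and globally for small data. For $s$ close to $-\frac12$, the class contains an equation with arbitrarily small $H^s$ data from which two different global dispersive solutions emanate, both of them limits of smooth solutions.
\end{abstract}

\subjclass[2020]{35Q55, 35A02}
\keywords{NLS problems, defocusing, negative Sobolev spaces, well-posedness, non-uniqueness}
\maketitle
\setcounter{tocdepth}{1}
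\tableofcontents

\section{Introduction}

This article is devoted to the following question.

\begin{question}
For a one-dimensional cubic defocusing Schr\"odinger flow which is not completely integrable, does initial data in $H^s$, $-\frac12<s<0$, determine the solution?
\end{question}

We prove that it always does when $s$ is close to $0$. When $s$ is close to $-\frac12$ it need not, even for small solutions which obey global dispersive bounds.

\subsection{Cubic NLS problems below $L^2$}
The defocusing cubic NLS
\begin{equation}\label{nls3}
iu_t+u_{xx}=|u|^2u
\end{equation}
is well-posed in $L^2(\R)$ \cite{Ts}, and its scaling exponent is $s=-\frac12$. For $s<0$ its flow is not uniformly continuous \cite{CCT1}, so solutions cannot be constructed by iterating around the linear flow. A priori bounds for some negative $s$ were found in \cite{KT1,CCT2}, by arguments which give no uniqueness. Conserved energies for all $s>-\frac12$ came in \cite{KT2,KVZ}. Finally Harrop-Griffiths, Killip and Vi\c{s}an \cite{HGKV} proved well-posedness for all $s>-\frac12$, using a family of flows which commute with \eqref{nls3}.

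Ifrim and Tataru \cite{IT} began the global study of the more general problem
\begin{equation}\label{nls}
iu_t+u_{xx}=C(u,\bar u,u),\qquad u(0)=u_0,
\end{equation}
where $C$ is the trilinear multiplier with symbol $c(\xi_1,\xi_2,\xi_3)$, symmetric in $\xi_1,\xi_3$. Such an equation typically has neither commuting flows nor conserved quantities.

\subsection{Global bounds: the results of \cite{IMT}}
Ifrim, Martinez and Tataru work under the following hypotheses.
\begin{enumerate}[label=(H\arabic*)]
\item Dyadic regularity: $|\partial^\alpha c|\lesssim_\alpha\prod_i\la\xi_i\ra^{-\alpha_i}$. Where $|\xi_1-\xi_2+\xi_3|\ll|\xi_3|\ll|\xi_1|\sim|\xi_2|$, the factor $\la\xi_3\ra^{-\alpha_3}$ improves to $(\la\xi_1\ra\la\xi_3\ra)^{-\alpha_3/2}$.
\item Conservative: $c(\xi,\xi,\xi)$ is real.
\item Defocusing: $c(\xi,\xi,\xi)\ge c_0>0$.
\end{enumerate}

\begin{theorem}[\cite{IMT}]\label{t:IMT}
Assume (H1)--(H3) and $-\frac12<s<0$. If $u_0\in L^2$ and $\|u_0\|_{H^s}\le\epsilon\ll1$, then the $L^2$ solution of \eqref{nls} is global, and
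\begin{equation}\label{disp}
\|u\|_{L^\infty_tH^s_x}\lesssim\epsilon,\qquad \|\la D\ra^{-\frac{1-4s}6}u\|_{L^6_{t,x}}\lesssim\epsilon^{\frac23}.
\end{equation}
\end{theorem}

They also prove bilinear bounds. The assumption $u_0\in L^2$ is made in \cite{IMT} because there was no local theory in $H^s$, and the existence of such a theory is left open there.

\subsection{Uniqueness and non-uniqueness: the new results}
Our first theorem supplies this theory near $L^2$. The Bourgain space $X^{-1/24}$ is defined in Section~\ref{s:not}.

\begin{theorem}\label{t:wp}
There is an absolute constant $s_0<0$ such that the following holds for $s_0<s<0$ and every symbol satisfying (H1)--(H3). For each $R$ there is $T>0$ such that every $u_0$ with $\|u_0\|_{H^s}\le R$ generates a unique solution $u\in C([0,T];H^s)\cap X^{-1/24}$ of \eqref{nls}. Moreover:
\begin{enumerate}[label=(\roman*)]
\item Continuous dependence: the map $u_0\mapsto u\in C([0,T];H^s)$ is continuous and extends the $L^2$ flow.
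\item Weak Lipschitz bound: $\|u-v\|_{L^\infty H^{-1/24}}\lesssim_R\|u_0-v_0\|_{H^s}$.
\item Small data: if $\|u_0\|_{H^s}\le\epsilon\ll1$, then $u$ is global and satisfies \eqref{disp}.
\end{enumerate}
\end{theorem}

The second shows that no such theory exists in the whole range of Theorem~\ref{t:IMT}.

\begin{theorem}\label{t:nu}
There are $s_1>-\frac12$ and a symbol satisfying (H1)--(H3) with the following property. For $-\frac12<s<s_1$ and every small $\epsilon>0$ there are $u_0$ with $\|u_0\|_{H^s}\le\epsilon$ and two different distributional solutions $u,v\in C(\R;H^s)$ of \eqref{nls} with data $u_0$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item Both $u$ and $v$ satisfy \eqref{disp}.
\item Each is the limit, weakly in $H^s$ at every time, of solutions whose data are in $H^\infty$ and converge to $u_0$ strongly in $H^s$.
\end{enumerate}
In particular, for some fixed time the $L^2$ flow has no continuous extension from a small ball of $H^s$ to the space of distributions.
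\end{theorem}

\begin{remark}
For the periodic cubic NLS, non-unique weak solutions were constructed in \cite{Ch}; see also \cite{Pe}. Theorem~\ref{t:nu} is of a different nature, as it concerns limits of exact smooth solutions; by \cite{HGKV} it is false for $c=1$. Our symbol couples only comparable frequencies, so the nonlinearity is well defined for all $u\in H^s$. Like a general symbol in the class of \cite{IMT}, it is not Hamiltonian.
\end{remark}

\begin{remark}
We do not find the sharp threshold, and our proofs give very small values of $|s_0|$ and $s_1+\frac12$. Heuristically, a wave at frequency $N$ has mass up to $\kappa=N^{-2s}$. The non-integrable effects on it have size $\kappa/N$, and its self-interaction can magnify them by $\kappa^{2/3}$ in unit time. This suggests the threshold $s=-\frac3{10}$, which we leave as a conjecture.
\end{remark}

\subsection{Further discussion}
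The proofs rest on four ideas.

\smallskip
\emph{1. Polynomial stability of the cubic NLS.} On each dyadic frequency block, \eqref{nls} is a polynomially small perturbation of \eqref{nls3}. Gronwall's inequality loses an exponential of the mass, and we replace this by a power. We start from Kaup's squared eigenfunction expansion \cite{Ka,Ya} and deform contours as in \cite{DZ}. The scattering data may be exponentially degenerate, so near the stationary point we follow a level curve of a harmonic function. Only the model \eqref{nls3} has to be integrable.

\smallskip
\emph{2. A dark soliton as an amplifier.} The position and momentum of a black soliton form a Jordan block. A weak potential can split it and cause instability \cite{PK}. We split it by a sequence of weak multiplicative kicks, and so amplify a perturbation by any prescribed power of the frequency.

\smallskip
\emph{3. Kicks from triple collisions.} A fast packet which crosses a wave multiplies it by a constant. If at that moment the packet gains mass from a third one, the multiplier depends on the position. In this way we produce all small smooth multipliers.

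\smallskip
\emph{4. A cascade from infinite frequency.} We place amplifiers at frequencies $N_j\to\infty$, active at times $1/j$, each feeding the one below it. A perturbation at arbitrarily high frequency then has a definite effect at a fixed frequency. This realizes the inverse cascade of errors proposed for fluids by Lorenz \cite{Lo}.

\subsection{An outline of the paper}
Section~\ref{s:not} recalls the function spaces. Section~\ref{s:lin} proves the stability of \eqref{nls3}, and Section~\ref{s:wp} deduces Theorem~\ref{t:wp}. The last three sections are independent of these two. The amplifier is built in Section~\ref{s:amp}, the kicks in Section~\ref{s:kick}, and Theorem~\ref{t:nu} is proved in Section~\ref{s:cas}.

\section{Notations and preliminaries}\label{s:not}

We write $C(u)=C(u,\bar u,u)$, and for three input frequencies we set
\[
\xi_4=\xi_1-\xi_2+\xi_3,\qquad d=|\xi_1-\xi_2|+|\xi_2-\xi_3|,\qquad \xi_*=\max_{i\le3}\la\xi_i\ra .
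\]

\subsection{Bourgain spaces}
Let $X^\sigma=X^{\sigma,5/8}$ and $Y^\sigma=X^{\sigma,-3/8}$ be the Schr\"odinger Bourgain spaces, restricted to $[0,T]$ with $T\le1$. Put $X=X^0$ and $Y=Y^0$. Recall that $\|u\|_X\lesssim\|u(0)\|_{L^2}+\|(i\partial_t+\partial_x^2)u\|_Y$.

\begin{lemma}\label{l:tri}
If the trilinear multiplier $M$ has a measurable symbol bounded by $\la d\ra^{1/2}$, then $\|M(u_1,\bar u_2,u_3)\|_Y\lesssim T^{1/8}\prod_i\|u_i\|_X$.
\end{lemma}

\begin{proof}
The time restriction gains $T^{1/8}$ from $X^{0,-1/4}$ to $Y$. The norms depend only on the moduli of the space-time Fourier transforms, so by symmetry we may take the symbol to be $\la\xi_1-\xi_2\ra^{1/2}$. Now use $L^{4/3}_tL^2_x\subset X^{0,-1/4}$, the bilinear bound $\|\la D\ra^{1/2}(u_1\bar u_2)\|_{L^2_{t,x}}\lesssim\|u_1\|_X\|u_2\|_X$, and $X\subset L^4_tL^\infty_x$.
\end{proof}

\subsection{Atomic spaces}
In Section~\ref{s:cas} we use $\cX=U^2_\Delta$ for solutions and $\cY=DU^2_\Delta$ for sources, see \cite{KT1,HHK}. The space $\cY$ contains $L^1L^2$ and the impulses $\delta_{t_0}f$ with $f\in L^2$. The space $\cX$ controls the Strichartz norms, and
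\begin{equation}\label{smooth}
\|P_{>N}u\|_{L^\infty_xL^2_t}\lesssim N^{-1/2}\|u\|_\cX,\qquad \|u\bar v\|_{L^2_{t,x}}\lesssim N^{-1/2}\|u\|_\cX\|v\|_\cX,
\end{equation}
the latter for Fourier supports at distance $\gtrsim N$. On a unit time interval the bilinear bound extends to $v\in V^2_\Delta$ with a factor $\log N$, by interpolation \cite[Proposition 2.20]{HHK}. By duality we get
\begin{equation}\label{double}
\|u_1\bar u_2u_3\|_\cY\lesssim N^{-1}\log N\prod_i\|u_i\|_\cX
\end{equation}
if $u_1,u_2$ have frequencies within $N/10$ of $\omega$, $u_3$ has frequencies within $N/10$ of $\omega'$, and $|\omega-\omega'|\ge N\ge2$.

\section{The linearized cubic NLS flow}\label{s:lin}

\subsection{A bound for the fundamental solution}
Here it is convenient to use the coupling constant $2$.

\begin{proposition}\label{p:G}
Let $u$ be a Schwartz solution of $iu_t+u_{xx}=2|u|^2u$ with $\|u\|_{L^2}\le\frac1{10}$. Let $G$ be the fundamental solution of $iz_t+z_{xx}=4|u|^2z+2u^2\bar z$, viewed as a system for $(z,\bar z)$. Then for $t>t'$,
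\[
|G(t,x;t',x')|\lesssim(t-t')^{-1/2}+(t-t')^6+\|u(t)\|_{L^\infty}.
\]
\end{proposition}

\begin{proof}
By translations and Galilean transformations we may take the two points to be $p=(t,0)$ and $p'=(0,0)$. Let $T=2+t$.

\emph{Step 1: Jost solutions.} The Lax pair is
\[
\psi_x=\begin{pmatrix}-i\lambda&u\\ \bar u&i\lambda\end{pmatrix}\psi,\qquad
\psi_t=\begin{pmatrix}-2i\lambda^2-i|u|^2&2\lambda u+iu_x\\ 2\lambda\bar u-i\bar u_x&2i\lambda^2+i|u|^2\end{pmatrix}\psi .
\]
For $\lambda=\xi+i\eta$, $\eta>0$, and $\theta=\lambda x+2\lambda^2t$, write the Jost solutions as
\[
\psi^+=e^{i\theta}m^+(w^+,1)^T,\qquad\psi^-=e^{-i\theta}m^-(1,w^-)^T,
\]
where $(m^\pm,w^\pm)\to(1,0)$ as $x\to\pm\infty$. The $x$ derivative of $|m^+|^2(1-|w^+|^2)$ is $-4\eta|m^+w^+|^2$. Hence $|w^+|<1\le|m^+|$. Furthermore
\[
w^+(x)=-\int_x^\infty e^{2i\lambda(y-x)}(u-\bar u(w^+)^2)\,dy,\qquad\log m^+(x)=-\int_x^\infty\bar uw^+\,dy,
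\]
and similarly for $\psi^-$. It follows that
\begin{equation}\label{jost}
|w^\pm|\le\min\big(\tfrac1{10}\eta^{-1/2},\ \eta^{-1}\|u(t)\|_{L^\infty}\big),\qquad 0\le\log|m^\pm|\le\eta^{-1}.
\end{equation}
The Schwarz--Pick lemma then gives $1-|w^+w^-|\gtrsim\min(\eta,1)$.

Let $\Phi(\lambda)$ be the transfer matrix of the Lax pair from $p'$ to $p$. It is entire and has determinant one. With the Wronskian $a=m^+m^-(1-w^+w^-)$, we have $\Phi=\Phi_++\Phi_-$, where
\[
\Phi_+=a^{-1}\psi^+(p)\,(-\psi_2^-,\psi_1^-)(p'),\qquad\Phi_-=a^{-1}\psi^-(p)\,(\psi_2^+,-\psi_1^+)(p').
\]
In the lower half-plane put $\Phi_\pm(\bar\lambda)=\sigma_1\overline{\Phi_\pm(\lambda)}\sigma_1$, where $\sigma_1$ exchanges the coordinates. The matrix $\Phi$ has the same symmetry. For $\eta>0$ we have $\|\Phi_+\|\|\Phi_-\|\lesssim1+\eta^{-2}$ and $\|\Phi_+\|/\|\Phi_-\|\approx e^h$, with the harmonic function
\[
h=-8t\xi\eta+\log\frac{|m^+(p)m^-(p')|}{|m^-(p)m^+(p')|}.
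\]
Consequently
\begin{equation}\label{Phi}
\|\Phi\|\lesssim(1+\eta^{-1})e^{|h|/2}.
\end{equation}

\emph{Step 2: the contour.} Fix $j,k$, and let $f_\pm$ and $f$ be the $(j,k)$ entries of $\Phi_\pm$ and $\Phi$. For every Lax solution, $(\psi_1^2,\psi_2^2)$ solves the linearized system. Kaup's completeness relation \cite{Ka,Ya}, which has no discrete terms in the defocusing case, therefore gives
\[
G_{jk}(p;p')=\frac{(-1)^k}{\pi}\int_\R\big(f_+^2(\lambda+i0)-f_+^2(\lambda-i0)\big)\,d\lambda
\]
as an oscillatory integral. For $\lambda<0$ replace $f_+^2$ by $f_+^2-f^2=-f_-^2-2f_+f_-$, which has the same jump. Move the upper contours to the segment $[0,i]$ followed by the rays $i+e^{\pi i/4}\R_+$ and $i+e^{3\pi i/4}\R_+$, and the lower contours symmetrically. Jordan's lemma justifies this, since $m^\pm-1$ and $w^\pm$ are $O_u(|\lambda|^{-1})$ up to the real axis.

By \eqref{jost}, $|f_+|^2$ on the right ray and $|f_-|^2$ on the left ray are $O(e^{-8t\xi^2})$. They contribute $O(t^{-1/2})$. The product $f_+f_-$ contains one factor $w^\pm(p)$ and one factor $w^\pm(p')$, so it is $O(\eta^{-3/2}\|u(t)\|_{L^\infty})$ on the rays. The vertical segments add up to $\int_{-i}^if^2\,d\lambda$. We must show that this integral of an entire function is $O(T^6)$.

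\emph{Step 3: the central integral.} By \eqref{Phi}, $\log\|\Phi\|\lesssim T+|\eta|^{-1}$ for $|\lambda|\le10$. On the boundary of the square with vertices $\pm10,\pm10i$ we have $|\eta|^{-1}\lesssim\Re(\frac1{10-\lambda}+\frac1{10+\lambda})$. The maximum principle gives
\begin{equation}\label{rough}
\log\|\Phi\|\lesssim T,\qquad|\lambda|\le5 .
\end{equation}

By \eqref{jost}, each $\log|m^\pm|$ is the Poisson integral of a positive measure of bounded mass. The weak type maximal inequality gives an absolute constant $C_0$ and points $\xi_\pm\in\pm[1,2]$ such that $|h+8t\xi\eta|\le C_0$ on the lines $\xi=\xi_\pm$. Consider $\tilde h=h-(C_0+1)\xi$ on the rectangle $[\xi_-,\xi_+]\times[T^{-2},1]$. It is at least $1$ on the left side and at most $-1$ on the right side. So each regular level set with value in $(-1,1)$ contains an arc from the bottom to the top. Since $|\nabla\tilde h|\lesssim T+\eta^{-2}$, the coarea formula provides such an arc $\Gamma$ of length $O(T^2)$. On $\Gamma$ we have $|h|\lesssim1$, hence $\|\Phi\|\lesssim T^2$.

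On the line $\eta=1$ we have $h=-8t\xi+O(1)$. Thus the same bound holds on the segment from the top of $\Gamma$ to $i$. Let $\lambda_0$ be the bottom of $\Gamma$. Beurling's projection theorem \cite{GM} in the disc $|\lambda-\lambda_0|<\frac12$ with $\Gamma$ removed, together with \eqref{rough}, yields
\[
\log\|\Phi(\lambda)\|\le2\log T+O\big(1+T|\lambda-\lambda_0|^{1/2}\big).
\]
So $\|\Phi\|\lesssim T^2$ also on $[\bar\lambda_0,\lambda_0]$. After reflection we have a path from $-i$ to $i$ of length $O(T^2)$ on which $|f|^2\lesssim T^4$.
\end{proof}

\subsection{Nonlinear stability}

\begin{proposition}\label{p:stab}
There is an absolute constant $K\ge1$ such that the following holds for large $A$ and $T\le1$. Let $w_1,w_2\in X$ solve $(i\partial_t+\partial_x^2)w_i=|w_i|^2w_i+f_i$, with $\|w_i(0)\|_{L^2}\le A$ and $\|f_i\|_Y\le A^{-K}$. Then $\|w_i\|_X\le A^K$ and
\[
\|w_1-w_2\|_X\le A^K\big(\|w_1(0)-w_2(0)\|_{L^2}+\|f_1-f_2\|_Y\big).
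\]
\end{proposition}

\begin{proof}
Let $w$ solve \eqref{nls3} with data $w_1(0)$. Mass conservation and Lemma~\ref{l:tri}, on intervals of length $\ll A^{-16}$, give $\|w\|_X\le A^{O(1)}$. We claim that solutions of $iz_t+z_{xx}=2|w|^2z+w^2\bar z+f$ satisfy
\begin{equation}\label{linX}
\|z\|_X\le A^{O(1)}(\|z(0)\|_{L^2}+\|f\|_Y).
\end{equation}
By approximation we may assume that all functions are Schwartz in $x$. By the same short intervals it suffices to bound $\|z\|_{L^\infty L^2}$. Let $z^0$ solve the free equation with the same data and source. Then $z-z^0$ solves the linearized equation with zero data and a source of $L^1_{t,x}$ norm $\lesssim\|w\|_{L^4_{t,x}}^2\|z^0\|_{L^2_{t,x}}$. Proposition~\ref{p:G}, after rescaling, gives $\|z\|_{L^{4/3}L^\infty}\le A^{O(1)}\|z^0\|_X$. Since $\|w^2z\|_{L^1L^2}\le\|w\|_{L^8L^4}^2\|z\|_{L^{4/3}L^\infty}$, we obtain \eqref{linX}.

Choose $1\ll K'\ll K$. If $\|w_1(0)-w_2(0)\|_{L^2}\le A^{-K'}$, then \eqref{linX} and a continuity argument give $\|w_i-w\|_X\le A^{O(1)-K'}$. The coefficients in the equation for $w_1-w_2$ then differ from those in \eqref{linX} by an amount which can be absorbed, and the conclusion follows. In particular each $w_i$ separately satisfies $\|w_i\|_X\le A^{O(1)}$. This settles the case of data at distance more than $A^{-K'}$.
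\end{proof}

\section{Well-posedness near $L^2$}\label{s:wp}

Here we prove Theorem~\ref{t:wp}. Put $\sigma=\frac1{24}$ and $s_0=-\frac{\sigma}{4K}$. Apply to $u$ the invertible multiplier $b(\xi)=c(\xi,\xi,\xi)^{1/2}$. This multiplies the symbol by $b(\xi_4)/(b(\xi_1)b(\xi_2)b(\xi_3))$, so we may assume that
\begin{equation}\label{c1}
|c-1|\lesssim\min(1,d/\xi_*).
\end{equation}
Since $\xi_*\lesssim\la\xi_4\ra\la d\ra$, Lemma~\ref{l:tri} gives
\begin{equation}\label{low}
\|C(u_1,\bar u_2,u_3)\|_{Y^{-3\sigma}}\lesssim T^{1/8}\prod_i\|u_i\|_{X^{-\sigma}}.
\end{equation}
The next lemma shows that a well chosen frequency block nearly solves \eqref{nls3}.

\begin{lemma}\label{l:block}
Let $u,v$ have $X^{-\sigma}$ norm at most $B$, and let $N$ be large. There are $a\in[N/4,N/2]$ and $a'\in[2N,4N]$ such that, with $\Pi$ the projection to $a\le|\xi|\le a'$ and $f(u)=\Pi C(u)-|\Pi u|^2\Pi u$,
\[
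\|f(u)\|_Y+\|f(v)\|_Y\lesssim N^{-1/8}B^3,\qquad\|f(u)-f(v)\|_Y\lesssim N^{-1/8}B^2\|u-v\|_{X^{-\sigma}}.
\]
\end{lemma}

\begin{proof}
Let $E$ be the $N^{1/2}$-neighborhood of $\{\pm a,\pm a'\}$. There are $\gtrsim N^{1/2}$ disjoint choices of $E$. So we can arrange that $\|P_Ew\|_{X^{-\sigma}}\lesssim N^{-1/4}\|w\|_{X^{-\sigma}}$ for $w=u,v,u-v$.

The symbol of $f$ is $m=\Pi(\xi_4)c-\Pi(\xi_1)\Pi(\xi_2)\Pi(\xi_3)$. On its support either $\xi_*\approx N$ or $d\approx\xi_*\gg N$. Thus $|m|\xi_*^{3\sigma}\lesssim N^{3\sigma}\la d\ra^{1/2}$, with a further factor $N^{-1/4}$ when $d\ge N^{1/2}$. If $d<N^{1/2}$ and $\xi_2\notin E$, the four values $\Pi(\xi_i)$ agree, and \eqref{c1} gives $|m|\lesssim N^{-1/2}$. So we always gain $N^{-1/4}$, either from the symbol or from the second input. Now apply Lemma~\ref{l:tri}.
\end{proof}

Let $u,v$ be solutions with data of $H^s$ norm at most $R$ and with $X^{-\sigma}$ norm at most $B$. For dyadic $N\ge N_0(R,B)$, Proposition~\ref{p:stab} applies to $\Pi u$ and $\Pi v$ with $A=N^{\sigma/2K}$. It gives
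\begin{align}
\|\Pi u\|_X&\le N^{\sigma/2},\label{w1}\\
\|\Pi(u-v)\|_X&\lesssim N^{3\sigma/4}\|u_0-v_0\|_{H^s}+N^{-1/10}B^2\|u-v\|_{X^{-\sigma}}.\label{w2}
\end{align}
Comparing $\Pi u$ with the solution of \eqref{nls3} with the same data, we also get
\begin{equation}\label{w3}
\|\Pi u\|_{L^\infty L^2}\le\|\Pi u_0\|_{L^2}+O(N^{-1/10}B^3).
\end{equation}

Use \eqref{w1} above frequency $N_0$ and \eqref{low} below it. This yields
\[
\|u\|_{X^{-\sigma}}\lesssim 1+R+T^{1/8}N_0^{3\sigma}B^3 .
\]
Take $B$ to be a large multiple of $1+R$, then $N_0$ large, then $T$ small. By a continuity argument, $L^2$ solutions satisfy $\|u\|_{X^{-\sigma}}\le B$ as long as they exist in $[0,T]$. By \eqref{w3} their $L^2$ norm stays bounded, so they exist on all of $[0,T]$. In the same way \eqref{w2} and \eqref{low} give
\[
\|u-v\|_{X^{-\sigma}}\lesssim\|u_0-v_0\|_{H^s}.
\]
This proves existence, by approximation with $L^2$ data, and also (ii). It proves uniqueness as well, since for arbitrary $B$ it holds on sufficiently short intervals. By \eqref{w3}, the high frequency tails in $L^\infty H^s$ are uniformly small for data in a compact subset of $H^s$. This gives $u\in C([0,T];H^s)$ and (i). Finally $T$ depends only on $R$, so (iii) follows from Theorem~\ref{t:IMT} by iteration and passage to the limit. \qed

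\section{The amplifier}\label{s:amp}

From now on $\nu>0$ is a small parameter, and
\[
\gamma=\nu^7,\qquad\tau=\nu^{-20},\qquad T=\tau^2,\qquad L=\tau^{1000}.
\]
Implicit constants may depend on the large integers $M,J,p,D$ introduced below, but not on $\nu$. We write $a\lea b$ if $a\lesssim\nu^{-k}b$ with an \emph{absolute} exponent $k$, independent of these integers.

Fix times $t_0\ge1$, $t_k=t_0+\nu+(k-1)\tau$ for $1\le k\le J$, and $t_*\in[t_J+1,T]$. By a \emph{kicked} equation on $[0,T]$ we mean one whose solution is multiplied by $e^{W_1(x)}$ at each time $t_k$ and by $e^{W_2(x)}$ at each time $t_k+\nu$, for $1\le k\le J$. Put
\[
g(t)=(\gamma\tau)^{\#\{k\ge1:\ t_k\le t\}},\qquad q=\sqrt2\tanh x,\qquad S=\operatorname{sech}^2x .
\]
Recall that $e^{-2it}q$ is the black soliton of \eqref{nls3}.

\begin{proposition}\label{p:amp}
Let $M,J$ be large. There are $W_1,W_2$, with $\nu^{-6}W_i$ in a bounded subset of $C_c^\infty$, and a function $U$ with the following properties. It is supported in $|x|\le2L$, it is bounded with all its $x$ derivatives, and it solves the kicked equation \eqref{nls3} with an error $\lea\nu^M$ in $L^\infty L^2$. For solutions of the kicked equation
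\begin{equation}\label{klin}
iy_t+y_{xx}=2|U|^2y+U^2\bar y+f
\end{equation}
put $\bfm(y)=\Re\int\bar Uy\,dx\big|_{t=t_*}$ and $F(t)=\|y(0)\|_{L^2}+\int_0^t\|f\|_{L^2}$, impulses being allowed in $f$. Then:
\begin{enumerate}[label=(\alph*)]
\item Growth bound: $\sup_t\|y(t)\|_{L^2}/g(t)\lea\sup_tF(t)/g(t)$.
\item Only one direction grows: $\|y\|_{L^\infty L^2}\lea F(T)+|\bfm(y)|$.
\item Amplification: $g(T)\lea|\bfm(y)|$ for the homogeneous solution with $y(0)=S$, and for the one which starts at time $t_0$ from $y(t_0)=U(t_0)$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section.

\subsection{The background}
Let $V=V_1+iV_2\in C_c^\infty(1,2)$ be a fixed function, chosen below. The function $e^{-2it}qe^W$ solves \eqref{nls3} if
\[
iW_t+W_{xx}+W_x^2+2(q'/q)W_x=q^2(e^{2\Re W}-1).
\]
Let $W(t,x)$ be the Taylor polynomial in $t$, of degree $M$, of the formal solution with $W(0)=\nu^6V$. For $0\le t\le\nu$ it equals $\nu^6(V+O(\nu))$ in $C_c^\infty(1,2)$, and it solves the equation up to $O(\nu^M)$. Set $W_1=W(0)$ and $W_2=-W(\nu)$. Let $Q=qe^{W(t-t_k)}$ on the intervals $[t_k,t_k+\nu)$, which we call \emph{double kicks}, and let $Q=q$ otherwise.

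Fix an even cutoff $\chi_0\ge0$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\chi=\chi_0(x/L)$. We solve $iA_t+A_{xx}=2|A|^2A$ approximately by the small dispersion expansion
\[
A=e^{-2it\chi^2}\Big(\chi+\sum_{l=1}^ML^{-2l}a_l(t,x/L)\Big).
\]
Here $a_l(0)=0$, and $i\partial_ta_l-4\chi_0^2\Re a_l$ is determined by the previous terms. Inductively, $a_l$ is a polynomial in $t$ of degree at most $4l$, with smooth coefficients supported in $1\le|x/L|\le2$. Then $U=AQ$ has the required accuracy.

\subsection{The flow between kicks}
We first work with data and sources in $H^1$. Write $y=e^{-2it\chi^2}w$ and $w=w_1+iw_2$. Outside the double kicks, the homogeneous equation \eqref{klin} becomes
\[
\partial_tw_1=L_-w_2,\quad\partial_tw_2=-L_+w_1,\qquad L_-=-\partial_x^2-2S,\quad L_+=-\partial_x^2+4\chi^2-6S,
\]
up to a real transport term and zero order terms, with coefficients $O(T^4/L)$ in $C^\infty$. Define
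\[
\ba=\frac{\int Sw_1}{\int S^2},\quad\bp=\int Sw_2,\quad\vartheta=\frac{\int Sqw_2}{\int Sq^2},\quad r_1=w_1-\ba S,\quad r_2=w_2-\vartheta q,
\]
and $\bE^2=\la L_+r_1,r_1\ra+\la L_-w_2,w_2\ra+2\bp^2$. We have
\[
\bE^2\approx\|r_1'\|_{L^2}^2+\|\chi r_1\|_{L^2}^2+\|r_2'\|_{L^2}^2+\int Sr_2^2 .
\]
Indeed $-\partial_x^2+4-6S$ has kernel $\R S$ and is at least $3$ on its complement, and a partition of unity on the scale $L$ transfers this to $L_+$. In the variable $\tanh x$, the form $\la L_-w_2,w_2\ra$ equals $\sum_l(l(l+1)-2)\alpha_l^2$, where $\alpha_l$ are the normalized Legendre coefficients of $w_2$ and $\bp^2=2\alpha_0^2$.

Both $\bE$ and $\bp$ are conserved up to the small terms. Modulo the same terms,
\[
\frac d{dt}\int\chi_0(x/\tau)w_1=-2\bp+O(\tau^{-1/2}\bE),\qquad\int\chi_0(x/\tau)w_1=2\ba+O(\tau^{1/2}\bE),
\]
and $\frac d{dt}\|w\|_{L^2}\lesssim\|\chi w_1\|_{L^2}$. Consider an interval $[t',t]$ without kicks, and let $e=\|f\|_{L^1H^1}+\tau^{-100}\|w\|_{L^\infty H^1}$ there. We obtain
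\begin{equation}\label{free}
\begin{gathered}
\bE(t)\lesssim\bE(t')+e,\qquad\bp(t)=\bp(t')+O(e),\\
\ba(t)=\ba(t')-\int_{t'}^t\bp+O\big((\tau^{1/2}+\tau^{-1/2}(t-t'))(\bE(t')+e)\big),\\
\|w(t)\|_{H^1}\lesssim\|w(t')\|_{H^1}+\la t-t'\ra\sup(|\ba|+\bE)+e .
\end{gathered}
\end{equation}

\subsection{The effect of a double kick}
Let $w^\circ$ solve the unkicked equation, with background $Aq$, and with the same value as $w$ just before $t_k$. The difference $w-w^\circ$ solves \eqref{klin} with sources and impulses which are linear in $w^\circ$ and supported in $1\le x\le2$. So its value after the double kick is a linear function of $w^\circ|_{[1,2]}$, bounded from $L^\infty H^1$ to $H^1$. The increment of $\Re\int\bar Uy$ obeys the same bound, because this quantity is conserved between kicks, up to $f$ and the error in $U$.

Suppose that $w^\circ$ is a uniformly smooth solution near $[1,2]$. The function $\tilde w=e^{-W}w$ is continuous at both kicks. Up to a potential of size $O(\nu^M)$, its equation is the unkicked one with the term
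\[
2iqW_x(\tilde w/q)_x-2iq^2(e^{2\Re W}-1)\Re\tilde w
\]
added to $\partial_t\tilde w$. This term vanishes for $\tilde w=iq$. In general, Taylor expansion in time shows that the effect of the double kick is $\gamma(\mathcal Dw^\circ(t_k)+O(\nu))$ in $C_c^\infty(1,2)$, plus $O(\nu^M)$ in $H^1$, where
\[
\mathcal Dw=2iqV'(w/q)'-4iq^2V_1\Re w .
\]
We choose $V$ so that the three numbers
\[
c_1=\int S\,\Im\mathcal DS,\qquad c_2=\int q\,\Re\mathcal DS,\qquad c_3=\int S\,\Im\mathcal Dq
\]
are nonzero. This is possible because each is a nonzero linear functional of $V$. Indeed $c_2=8\int V_2qS(1-S)$ and $c_3=-4\int V_1Sq^3$, while $c_1$ is the integral of $V_1$ against $-2(Sq(S/q)')'-4q^2S^2$, a function which is analytic for $x>0$ and unbounded at $0$.

For a general solution, $\ba$ and $\vartheta$ vary by $O(\bE+e)$ along the unkicked flow in time $\nu$. So $w^\circ=\ba(t_k)S+i\vartheta(t_k)q+O(\bE+e)$ in $H^1(1,2)$. The effect of the double kick is therefore
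\begin{equation}\label{dk}
\gamma\ba(t_k)(\mathcal DS+O(\nu))+O(\bE+e).
\end{equation}

\subsection{The cone argument}
Let $\ba_k$ be the value of $\ba$ just before $t_k$, and
\[
E_k=\sup_{t<t_k}\big(\bE+\tau^{-10}\|w\|_{H^1}\big)+\|f\|_{L^1H^1}.
\]
By \eqref{free} and \eqref{dk},
\begin{equation}\label{rec}
\ba_{k+1}=-\gamma\tau(c_1+O(\nu))\ba_k+O(\tau E_k),\qquad E_{k+1}\lesssim E_k+\gamma|\ba_k| .
\end{equation}
With $F_1=\|y(0)\|_{H^1}+\|f\|_{L^1H^1}$ we also have
\begin{equation}\label{mass}
\bfm(y)=\sum_{k=1}^J\big(\gamma(c_2+O(\nu))\ba_k+O(E_k)\big)+O(L^{1/2}F_1).
\end{equation}
Before the first kick and after the last one, \eqref{free} allows only growth $\lea1$. By \eqref{rec}, $\gamma|\ba_k|+E_k$ grows by a factor $O(\gamma\tau)$ at each step. So the propagator from $t'$ to $t$ has $H^1$ norm $\lea g(t)/g(t')$. This proves (a) in $H^1$.

Say that $y$ is \emph{in the cone} at step $k$ if $\gamma|\ba_k|\ge K_0E_k$, with $K_0$ a large constant. In that case $|\ba_{k+1}|\approx\gamma\tau|\ba_k|$ and $E_{k+1}\lesssim\gamma|\ba_k|$. Since $\gamma\tau=\nu^{-13}$, the solution stays in the cone. Outside the cone we have $E_{k+1}\lesssim E_k$.

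If $y$ is not in the cone at step $J-1$, it follows that $\|y\|_{L^\infty H^1}\lea F_1$. If it is, then the term $\gamma c_2\ba_J$ dominates the sum in \eqref{mass}, and $\|y\|_{L^\infty H^1}\lea|\ba_J|\lea|\bfm(y)|+F_1$. This proves (b) in $H^1$.

For (c), the data $S$ give $\ba_1\approx1$ and $E_1\lesssim\tau^{-8}$, so this solution is in the cone from the first step. For the other solution we subtract the scaling mode
\[
w^\sharp=\chi(xq)'-4i(t-t_0)\chi^3q .
\]
It solves the unkicked equation up to $O(\tau^{-400})$ in $H^\infty$, and each double kick changes it by $O(\gamma)$. So $w-w^\sharp$ has data $O(1)$ in $H^\infty$ and a source $O(\gamma)$. We apply the preceding analysis to this difference. By parity it starts with $\bp=0$. Near $[1,2]$ we have $w=q+O(\nu)$ at time $t_1$, so the first double kick produces $\bp=\gamma(c_3+O(\nu))$. By \eqref{free},
\[
\ba_2=-\gamma\tau(c_3+O(\nu))+O(\tau^{1/2}),\qquad E_2\lesssim1 .
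\]
Thus $\gamma|\ba_2|\approx\nu^{-6}$, and we are in the cone at step $2$. In both cases (c) follows from \eqref{mass}. The contribution $O(L)$ of $w^\sharp$ to $\bfm$ is negligible for large $J$.

\subsection{Data and sources in $L^2$}
Let $y^0$ solve the kicked equation \eqref{klin} without the term $U^2\bar y$, with the same data and source. Then $\|y^0(t)\|_{L^2}\lesssim F(t)$. The normal form correction $y^1=-\frac12U^2(1-\partial_x^2)^{-1}\bar y^0$ satisfies $(i\partial_t+\partial_x^2)y^1=U^2\bar y^0$, up to sources and impulses whose total $H^1$ size on $[0,t]$ is $\lea F(t)$. So $y-y^0-y^1$ solves \eqref{klin} with data and source of $H^1$ size $\lea F(t)$. The $H^1$ versions of (a) and (b) now give the stated ones. \qed

\section{Producing the kicks}\label{s:kick}

Let $n=\nu^{-p}$, with $p$ large. A \emph{pair} is a solution $(B,B')$ on $[0,T]$ of
\begin{equation}\label{pair}
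iB_t+B_{xx}=(|B|^2+i|B'|^2)B,\qquad iB'_t+B'_{xx}=|B'|^2B',
\end{equation}
concentrated near two frequencies $k,k'$, which are distinct fixed positive multiples of $n$. In this section primes are labels, not derivatives.

\begin{proposition}\label{p:kick}
Let $\nu^{-6}W$ lie in a bounded subset of $C_c^\infty$, and let $t_\star\in[1,T-\frac12]$. There is a number of pairs, depending only on $p$, such that for any assignment of their frequencies the pairs and bounded complex coefficients $c_B$ can be chosen as follows.
\begin{enumerate}[label=(\roman*)]
\item Each $B$, and likewise each $B'$, satisfies for all $l\ge0$
\begin{equation}\label{Bb}
\|(\partial_x-ik)^lB\|_{L^2}^2\lesssim_l(\nu n)^{2l}\nu^3n,\qquad\|B\|_{L^\infty}^2\lesssim\min\Big(n^2,\frac{\nu}{|t-t_\star+(\nu n)^{-1}|}\Big).
\end{equation}
\item Let $\bV=\sum c_Bk^{-1}\Im(\bar BB_x)$. There is a bounded function $\Xi$ with $\partial_t\Xi=-i\bV-W\delta_{t_\star}$ and
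\begin{equation}\label{Xi}
\begin{gathered}
\|\Xi_x\|_{L^\infty L^2}\lea n^{1/2},\qquad\|\Xi_x\|_{L^1H^1}+\|\Xi_x^2\|_{L^1L^2}\lea n^{-1/2},\\
|\Xi|\lea n^{-1/2}\quad\text{if }|x|\le3L\text{ and }|t-t_\star|\ge L^2/n .
\end{gathered}
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Translate time so that $t_\star=0$.

\emph{Step 1: one pair.} Let $\kappa=\nu^3n$. Fix $b_0\in C_c^\infty$ with unit $L^2$ norm, and let $b$ range over a bounded subset of $C_c^\infty$. Take
\[
B(0)=(\kappa/\nu)^{1/2}b_0(x/\nu)e^{ikx+i\nu nx^2/4},\qquad B'(0)=\kappa^{1/2}b(x)e^{ik'x+i\nu nx^2/4}.
\]
The quadratic phase makes the packets disperse before their self-interaction matters. To see this we apply to $B$ the operators
\[
Z_1=(\nu n)^{-1}(\partial_x-ik),\qquad Z_2=\nu^2n\big(x-2kt+2i(1+\nu nt)Z_1\big),
\]
and to $B'$ their analogues with $k'$. They commute with the free flow. Each is a multiple of $\partial_x$ conjugated by a phase, and the multiple does not depend on $k$. Since \eqref{pair} is gauge invariant in each component, Moser estimates bound all the norms $\|Z_i^lB\|_{L^2}$ and $\|Z_i^lB'\|_{L^2}$ by $O(\kappa^{1/2})$, as long as $\int(\|B\|_{L^\infty}^2+\|B'\|_{L^\infty}^2)\,dt\le1$. The case $l=1$ gives
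\begin{equation}\label{mod}
\|\partial_x|B|\|_{L^2}\lesssim\kappa^{1/2}\min\big(\nu n,\ \nu^{-1}|1+\nu nt|^{-1}\big),
\end{equation}
and hence the $L^\infty$ bound in \eqref{Bb}. Its time integral is $O(\nu\log n)\ll1$. This closes the bootstrap and proves (i).

Interpolation between powers of $Z_1$ and $Z_2$ also gives
\begin{equation}\label{mom}
\|(x-2kt)^lB\|_{L^2}\lesssim_l(1+\nu n|t|)^l\kappa^{1/2}.
\end{equation}
Let $\rho=|B|^2$ and $\rho'=|B'|^2$. By \eqref{mom} and \eqref{Bb}, for $|t|\ge\nu^{-1/2}/n$ the product $\rho\rho'$ is $O(n^{-10})$ in $H^1\cap L^1$.

\emph{Step 2: the gauge.} We have $\rho_t+2\partial_x\Im(\bar BB_x)=2\rho\rho'$. With time integrals starting at the initial time, put
\[
\Theta(t,x)=\frac1{2k}\Big(\int_x^\infty\rho\,dy-2\int^t\!\!\int_x^\infty\rho\rho'\,dy\,dt\Big).
\]
Then $\Theta_t=k^{-1}\Im(\bar BB_x)$. Let $H(x)$ be the same expression at the final time, with $\int_x^\infty\rho$ replaced by $\int_\R\rho$. Thus $H=O(\nu^3)$ and $H_x=k^{-1}\int\rho\rho'\,dt$.

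The function $\Theta-1_{t>0}H$ satisfies \eqref{Xi}. The pointwise bound follows from \eqref{mom}. The $x$ derivative is $-\rho/2k$, plus a term which is negligible for $|t|\ge\nu^{-1/2}/n$ and which is $\lea1$ in $H^1$ otherwise. For $\rho/2k$ we use \eqref{Bb} and \eqref{mod}.

\emph{Step 3: the profile.} For $|t|\le\nu^{-1/2}/n$, factor out of $B$ and $B'$ the constant $\kappa^{1/2}$ and the quadratic solutions of the eikonal equation. The amplitudes have Sobolev norms $\lea1$ of each order up to four. Dropping their second derivatives from \eqref{pair} therefore changes them by $\lea n^{-1}$ in $H^2$. In the resulting transport equations, $\rho'=\kappa|b(y)|^2/(1+\nu nt)$ on the ray $x=y+(2k'+\nu ny)t$. The measure $\rho\,dx$ is carried along the rays $x=y+(2k+\nu ny)t$, with the gain $\exp(2\int_0^t\rho')=1+O(\nu^3)$. So, up to an error $\lea n^{-1}$ in $H^1\cap L^1$,
\[
H_x=\frac\kappa k\int\frac{|b_0(y/\nu)|^2}{\nu}\,\frac{\rho'\exp(2\int_0^t\rho')}{2k+\nu ny}\bigg|_{t=\frac{x-y}{2k+\nu ny}}dy=\frac{\nu^6n^2}{2k^2}\Big(\big|b\big((1-\tfrac{k'}k)x\big)\big|^2+O(\nu)\Big),
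\]
with $O(\nu)$ understood in $C_c^\infty$.

\emph{Step 4: superposition.} Let $w\in C_c^\infty$, and let $\omega$ be a real cutoff equal to $1$ on its support. Then $w=\frac14\sum_{l=0}^3i^l|w+i^l\omega|^2$. So with four pairs we can make $-i\sum c_BH_x$ agree with $W_x$, up to $O(\nu^7)$ in $C_c^\infty$ and the errors $\lea n^{-1}$. Four more pairs, with coefficients $O(\nu)$, reduce the remainder to $O(\nu^8)$. After $p$ steps it is $O(n^{-1})$. One last pair with $b=0$, for which $H=\kappa/2k$, adjusts the constant of integration. Finally set $\Xi=-i\sum c_B\Theta-1_{t>0}W$.
\end{proof}

\section{The cascade}\label{s:cas}

\subsection{The stages and the symbol}
Put $N=\tau n=\nu^{-p-20}$. Fix $p$ so large that all the powers of $\nu^{-1}$ hidden in the signs $\lea$ are at most $N^{1/1000}$. Then fix $M$ and $J$ so that $\nu^M\le N^{-2}$ and $g(T)\ge N^4$. Realizing the $2J$ kicks by Proposition~\ref{p:kick} takes some number $D_0$ of packets. Let $D\gg D_0$ be a large even integer.

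For large $j$, \emph{stage} $j$ is this configuration with $N=N_j=10^{Dj}$, written in the frame
\[
u(t,x)=\tau e^{i(N_jx-N_j^2t)}\,\tilde u\big(\tau^2t,\ \tau(x-x_j-2N_jt)\big).
\]
The interval $[0,T]$ corresponds to $0\le t\le1$. We let $t_0$ and $t_*$ correspond to $t=1/j$ and $t=1/(j-1)$. We choose the $x_j$ so that the lines $x=x_j+2N_jt$ and $x=x_{j+1}+2N_{j+1}t$ meet at $t=1/j$. The packets are placed at the original frequencies $10^iN_j$, $1\le i\le D_0$. From now on $\bV$ and $\Xi$ denote sums over all the kicks of a stage. Changing frames alters our norms by factors $\lea1$, and we do so freely.

Let $\phi$ be a cutoff equal to $1$ on $[-\frac1{20},\frac1{20}]$ and supported in $[-\frac1{10},\frac1{10}]$. Let $C_0$ be the trilinear form with symbol $\phi(\frac{\xi_1-\xi_2}{\la\xi_2\ra})\phi(\frac{\xi_3-\xi_2}{\la\xi_2\ra})$. Write $u^\omega$ for the result of applying the multiplier $\phi(10^{3D}(\xi/\omega-1))$ to $u$. Our nonlinearity is
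\begin{equation}\label{C}
\begin{aligned}
C(u)=C_0(u)&+\sum_j\sum_{\text{pairs}}\Big(i|u^{\omega'}|^2u^\omega+c_B\frac{\Im\big(\overline{u^\omega}(\partial_x-iN_j)u^\omega\big)}{\omega-N_j}u^{N_j}\Big)\\
&+\sum_jI_j(u),\qquad\qquad I_j(u)=i|u^{N_{j+1}}|^2u^{N_j},
\end{aligned}
\end{equation}
where $\omega,\omega'$ are the frequencies of a pair of stage $j$. On the support of the symmetrized symbol all the $\la\xi_i\ra$ are comparable, and $|\partial^\alpha c|\lesssim\xi_*^{-|\alpha|}$. Also $c(\xi,\xi,\xi)=1$. So (H1)--(H3) hold. By the Coifman--Meyer theorem, each of the three parts of \eqref{C} maps $(L^6)^3$ to $L^2$.

\subsection{The approximate solution}
We work in the frame of stage $j$. Truncate each packet smoothly to frequencies within $\nu^{1/2}n$ of its center. By \eqref{Bb} this causes errors $O(N^{-10})$, which we ignore. Let $K_j$ be the sum of the packets. Let $\Pi$ be a smooth projection to $|\xi|\lesssim\nu^{1/4}n$, and put $A_j=\Pi(e^\Xi U)$. The jumps of $\Xi$ and $U$ cancel, so $A_j$ is continuous in time. We claim that
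\begin{equation}\label{A}
\|A_j-U\|_{L^3L^6}+\|(i\partial_t+\partial_x^2-\bV)A_j-|A_j|^2A_j\|_{L^1L^2}\lea N^{-1/3},\qquad\|A_j\|_\cX\lea1 .
\end{equation}
The first bound follows from the last line of \eqref{Xi}. Next, up to the error in $U$,
\[
(i\partial_t+\partial_x^2-\bV)(e^\Xi U)=e^\Xi\big(|U|^2U+2\Xi_xU_x+(\Xi_{xx}+\Xi_x^2)U\big).
\]
The commutator $[\Pi,\bV]$ sees only frequencies $\gtrsim\nu^{1/4}n$, where $e^\Xi U$ has $L^2$ norm $\lea n^{-1/2}$. Since $\|\bV\|_{L^1L^\infty}\ll1$, the second bound follows from \eqref{Xi}. It implies the third.

Fix large $j_0<\ell$. We look for solutions of the form
\[
u=\sum_{j=j_0}^\ell(K_j+A_j+y_j).
\]
Here $y_j$ has frequencies in the block $10^{-D/2}N_j\le|\xi|<10^{D/2}N_j$, the first block being extended to $0$ and the last one to $\infty$. All constants will be independent of $j_0$ and $\ell$.

Let $\cV y$ be the part of $C(K_j+y)$ which is linear in $y$. By \eqref{Bb},
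\begin{equation}\label{V}
\int\|\cV(t)\|_{L^2\to L^2}\,dt\lesssim\nu\log n\ll1 .
\end{equation}
Let $\cA y=\Pi(2|U|^2y+U^2\bar y)$. The projection of \eqref{nls} to block $j$ is
\begin{equation}\label{yj}
(i\partial_t+\partial_x^2-\cV-\cA)y_j=\cN_j(y_j)+1_{j<\ell}\,I_j(u)+R_j(u).
\end{equation}
Here $R_j(u)=P_jC_0(u)-C_0(P_ju)$, with $P_j$ the projection to the block. This term involves only frequencies within a factor $2$ of the ends of the block, so it is cubic in the $y_i$. The term $\cN_j$ collects everything else.

\begin{lemma}\label{l:N}
Let $\varrho_j=N_j^{-1/20}$. Then $\|\cN_j(0)\|_\cY\lea N_j^{-1/3}$. If $y,y'$ have $\cX$ norm $\lea\varrho_j$, then for every $t$
\[
\|\cN_j(y)-\cN_j(y')\|_{\cY[0,t]}\lea\varrho_j\|y-y'\|_{\cX[0,t]}.
\]
\end{lemma}

\begin{proof}
On $K_j+A_j$ the form \eqref{C} reduces to the nonlinearities in \eqref{pair} and \eqref{A}. This gives the first bound. Terms which are at least quadratic in $y$ are estimated by Strichartz norms, with the packets in $L^2L^\infty$.

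Three kinds of linear terms remain. In those with one packet and one factor $A_j$, the function $y$ is at a packet frequency, and \eqref{smooth} gains $N^{-1/2}$. In the terms of $C_0$ with two factors $A_j$, we replace $A_j$ by $U$ using \eqref{A}, and split $y$ at frequency $\mu=n^{1/10}$. For $P_{\le\mu}y$ these terms agree with $\cA P_{\le\mu}y$ up to negligible errors. For $P_{>\mu}y$, both they and $\cA P_{>\mu}y$ gain $\mu^{-1/2}$ by local smoothing. Finally the first block contains the term $I_{j_0-1}$, to which \eqref{double} applies.
\end{proof}

\subsection{The linear estimates}

\begin{lemma}\label{l:lin}
Parts (a)--(c) of Proposition~\ref{p:amp} hold for the equation
\[
(i\partial_t+\partial_x^2-\cV-\cA)y=f,
\]
with $y$ measured in $\cX[0,t]$ and with $F(t)=\|y(0)\|_{L^2}+\|f\|_{\cY[0,t]}$.
\end{lemma}

\begin{proof}
After subtracting the free solution with source $f$, we may assume that $f\in L^1L^2$. Put $\tilde y=e^{-\Xi}y$ and $y_*=P_{\le\mu}\tilde y$, with a smooth even cutoff at $\mu=n^{1/10}$. The function $\tilde y$ undergoes exactly the prescribed kicks. Between them,
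\[
(i\partial_t+\partial_x^2)\tilde y=e^{-\Xi}\big((\cV-\bV)y+\cA y+f\big)-2\partial_x(\Xi_x\tilde y)+(\Xi_{xx}-\Xi_x^2)\tilde y .
\]
We apply $P_{\le\mu}$ and estimate the errors in $L^1L^2$, relative to $\|y\|_{L^\infty L^2}$. By Bernstein's inequality and \eqref{Xi}, the last two terms are $\lea\mu^{3/2}n^{-1/2}$. The functions $(\cV-\bV)y$ and $(1-\Pi)(2|U|^2y+U^2\bar y)$ have frequencies $\gtrsim\nu^{1/4}n$. For any such $h$,
\[
\|P_{\le\mu}(e^{-\Xi}h)\|_{L^2}\lea\mu^{1/2}n^{-1}\|\Xi_x\|_{L^2}\|h\|_{L^2}\lea\mu^{1/2}n^{-1/2}\|h\|_{L^2}.
\]
Removing the factor $e^{\bar\Xi-\Xi}$ in front of $U^2\bar{\tilde y}$ costs $n^{-1/2}$. Commuting $P_{\le\mu}$ with $|U|^2$, $U^2$ and $e^{W_i}$ costs $\mu^{-1}$. So $y_*$ solves \eqref{klin} with data and source of size $\lea F(t)+\mu^{-1}\|y\|_{\cX[0,t]}$ on $[0,t]$.

Conversely $y=y_*+P_{>\mu}y+P_{\le\mu}((1-e^{-\Xi})y)$. We insert this in $\cA y$ and use \eqref{smooth}, \eqref{Xi} and \eqref{V}. This gives
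\[
\|y\|_{\cX[0,t]}\lea F(t)+\|y_*\|_{L^\infty([0,t];L^2)}+\mu^{-1/2}\|y\|_{\cX[0,t]}.
\]
Also $|\bfm(y)-\bfm(y_*)|\lea n^{-1/2}\|y\|_\cX$. Absorbing the small terms, we get (a) and (b).

For (c), compare $y_*$ with the corresponding solution of \eqref{klin}. By (a), the difference has data and source $\lea\mu^{-1}g(t)$ on $[0,t]$. By Proposition~\ref{p:amp}(a) it changes $\bfm$ by $\lea\mu^{-1}g(T)$, which is negligible.
\end{proof}

\subsection{The first solution}
Write $\bfm_j$ for the functional $\bfm$ of stage $j$, and $S_j$ for the function $\Pi S$ of that stage. Given $f$, consider the equation of Lemma~\ref{l:lin} with the conditions
\begin{equation}\label{bvp}
y_j(0)=\theta_jS_j\ \text{ for some }\theta_j\in\R,\qquad\bfm_j(y_j)=0 .
\end{equation}
By (a) and (c) there is a unique solution, and $|\theta_j|\lea\|f\|_\cY$. By (b), $\|y_j\|_\cX\lea\|f\|_\cY$.

In view of Lemma~\ref{l:N} and \eqref{double}, the system \eqref{yj}, \eqref{bvp} is therefore a contraction on the set where $\|y_j\|_\cX\le\varrho_j$ for all $j$. Its fixed point is an exact $L^2$ solution $u=u^{(\ell)}$ of \eqref{nls} on $[0,1]$.

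\subsection{The second solution}
Let $v$ be the solution with data $u(0)+\theta S_\ell$, where $\theta>0$. Put
\[
z_j=P_j(v-u),\qquad Z_j=\|z_j\|_\cX,\qquad\bar Z_j=\max_{j\le i\le\ell}Z_i,\qquad m_j=\bfm_j(z_j).
\]

\begin{proposition}\label{p:cas}
Suppose that $v$ exists on $[0,1]$ and that $Z_j\le\varrho_j$ for all $j$. Then $Z_j\le N_j^{1/100}|m_j|$ for all $j$, and $Z_j\ge N_jZ_{j+1}$ for $j<\ell$.
\end{proposition}

\begin{proof}
We subtract the equations \eqref{yj} for $u$ and $v$. Write $N=N_j$ and $g=g(T)$ for stage $j$.

\emph{Step 1: the ends of the blocks.} Let $Y_i$ be the $\cX$ norm of $u$, or of $v$, at frequencies within a factor $10^i$ of $10^{D/2}N_j$. For $i\le D/2-D_0-2$ the data vanish at these frequencies, and only $C_0$ has output there. So $Y_i\lesssim Y_{i+1}^3$, while $Y_{i+1}\lesssim\varrho_j$. Now $g$ is a power of $N$ which does not depend on $D$. Taking $D$ large, we obtain
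\[
\|R_j(v)-R_j(u)\|_\cY\le g^{-3}(Z_{j-1}+Z_j+Z_{j+1}),
\]
where terms with indices outside $[j_0,\ell]$ are omitted.

\emph{Step 2: the link between two stages.} We claim that $I_j(v)-I_j(u)$ acts on $z_j$ as a jump at time $1/j$, equal to
\begin{equation}\label{jump}
\frac{m_{j+1}}{N_{j+1}-N_j}\,U_j(1/j).
\end{equation}
Here $U_j$ is the background of stage $j$, and everything is in the original variables. The error is a source $\lea N^{-1}(\varrho_j\bar Z_{j+1}+\|z_j\|_{\cX[0,t]})$ in $\cY[0,t]$, together with a correction of $z_j$ described below.

By \eqref{double}, all the terms are acceptable except $2i\Re(\bar A_{j+1}\zeta)A_j$, where $\zeta=(v-u)^{N_{j+1}}$. The product $A_{j+1}A_j$ is negligible outside an interval $I$ centered at $1/j$, with $|I|\lea N^{-1}$. No kick of either stage is near $I$. So by \eqref{Xi} we may replace $A_j$ and $A_{j+1}$ on $I$ by the free waves which agree with $U_j$ and $U_{j+1}$ at time $1/j$. The $L^\infty$ errors are $\lea N^{-1/2}$.

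On $I$ the packets of both stages are $\lea1$ in $L^\infty$. Hence the source in the equation for $\zeta$ is $\lea|I|^{1/2}\bar Z_{j+1}$ in $L^1(I;L^2)$, and we may replace $\zeta$ by a free wave too. These replacements cost $\lea N^{-3/2}\bar Z_{j+1}$ in $L^1L^2$.

For free waves $w_i=e^{it\partial_x^2}f_i$ with our frequency localizations, the only resonance is $\xi_1=\xi_2$. So the Fourier transform of $\int_\R e^{-it\partial_x^2}(w_1\bar w_2w_3)\,dt$ is
\[
\hat f_3(\xi)\int\frac{\hat f_1(\eta)\overline{\hat f_2(\eta)}}{2|\eta-\xi|}\,d\eta .
\]
Up to negligible tails, $U_j$ and $U_{j+1}$ have frequency width $\lea1$. So we may replace $|\eta-\xi|$ by $N_{j+1}-N_j$, and we obtain \eqref{jump}.

Finally we concentrate the source at time $1/j$. This amounts to subtracting from $z_j$ a function supported in $I$, of $\cX$ norm $\lea N^{-1}\bar Z_{j+1}$. The subtraction does not affect $m_j$. It adds a source $\lea N^{-2}\bar Z_{j+1}$, because $\cV+\cA$ has norm $\lea1$ on $I$.

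\emph{Step 3: the induction.} For $j=\ell$ we set $m_{\ell+1}=\bar Z_{\ell+1}=N_\ell\theta$, so that the initial data play the role of \eqref{jump}. Lemmas~\ref{l:N} and~\ref{l:lin}(a) first give
\[
\sup_t\frac{\|z_j\|_{\cX[0,t]}}{g(t)}\lea N^{-1}\bar Z_{j+1}+g^{-3}Z_{j-1}.
\]
By induction upward from $j_0$ this implies $Z_j\le g\bar Z_{j+1}$, and the term $g^{-3}Z_{j-1}$ may be dropped here and below. So all the error sources together are $\lea\varrho_jN^{-1}\bar Z_{j+1}\,g(t)$ on $[0,t]$. Let $z_j^0$ be the solution of the linear equation generated by \eqref{jump} alone. Lemma~\ref{l:lin}(a),(c) gives
\[
\|z_j^0\|_\cX\lea gN^{-1}|m_{j+1}|\lea|\bfm_j(z_j^0)|,\qquad\|z_j-z_j^0\|_\cX\lea\varrho_j\,gN^{-1}\bar Z_{j+1}.
\]

Now we argue downward from $\ell$. Suppose that $\bar Z_{j+1}\le N_{j+1}^{1/100}|m_{j+1}|$. Then $z_j-z_j^0$ is negligible in these bounds, and
\[
Z_j\lea gN^{-1}|m_{j+1}|\lea|m_j|\lea Z_j .
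\]
Since $g\ge N^4$, it follows that $Z_j\ge N\bar Z_{j+1}$ and $\bar Z_j=Z_j\le N^{1/100}|m_j|$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:nu}}
By the $L^2$ local theory, $v$ exists on $[0,1]$ and depends continuously on $\theta$ as long as the $Z_j$ remain bounded. Increase $\theta$ from $0$ until $\max_jZ_j/\varrho_j=1$. This happens for some $\theta\lea\varrho_\ell$, and we call the resulting solution $v^{(\ell)}$. By Proposition~\ref{p:cas} the maximum is attained at $j_0$. Hence
\begin{equation}\label{gap}
|\bfm_{j_0}(P_{j_0}(v^{(\ell)}-u^{(\ell)}))|\ge N_{j_0}^{-1/10}\qquad\text{for every }\ell .
\end{equation}

The initial data have compact Fourier support. By \eqref{Bb}, their mass in block $j$ is $O(\nu_j^3N_j)$. Put $s_1=-\frac12+\frac1{p+20}$, so that $N_j^{1+2s_1}=\nu_j^{-2}$. Then block $j$ has squared $H^{s_1}$ norm $O(\nu_j)$. These bounds are summable, and their sum is as small as we wish if $j_0$ is large.

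Pass to a subsequence in $\ell$ along which each $\theta_j$ in \eqref{bvp} converges. Then $u^{(\ell)}(0)$ and $v^{(\ell)}(0)$ converge in $H^{s_1}$ to the same function $u_0$. By Theorem~\ref{t:IMT} all these solutions are global and obey \eqref{disp} uniformly, at both regularities $s$ and $s_1$.

Because $C$ couples only comparable frequencies, each Littlewood--Paley piece of the solutions has a uniformly bounded time derivative in $L^2$. Along a further subsequence all these pieces converge locally uniformly. Each piece of the nonlinearity is a finite sum of trilinear forms in such pieces, with integrable kernels, so it converges too. The limits $u$ and $v$ thus solve \eqref{nls} with data $u_0$, and they satisfy \eqref{disp}. They are bounded in $H^{s_1}$, and hence continuous in $H^s$ for $s<s_1$.

The left side of \eqref{gap} is a pairing at time $1/(j_0-1)$ with a fixed $H^\infty$ function. It passes to the limit, so $u$ and $v$ differ at that time. \qed

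\end{document}
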